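# On the van der Waals interaction between a molecule and a plate made of atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a neutral molecule in front of a thick crystalline plate. All electrons, those of the plate included, obey the many-body Schrödinger equation with Coulomb forces. The crystal consists of closed-shell atoms, for instance helium, and its lattice constant is large but fixed. We prove that it has a macroscopic dielectric function $\varepsilon(i\xi)$. We then prove that the interaction energy at distance $r$ is $-C_3r^{-3}+o(r^{-3})$, uniformly as the plate becomes half-infinite, where $C_3>0$ is exactly the coefficient predicted by Lifshitz. No mean-field, dipole or oscillator approximation is made.

## 1. Introduction

A neutral molecule is attracted by a solid surface. Without retardation, the energy decays like the inverse cube of the distance. Lennard-Jones [LJ] explained this by letting the molecule interact with its mirror image, which presumes that the solid follows the molecular electrons instantaneously. A real solid responds on the same time scale as the molecule. Lifshitz's theory [Li], see also Zaremba and Kohn [ZK], accounts for this. For an atom with polarizability $\alpha$ it predicts

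$$W(r)\sim-\frac1{4\pi r^3}\int_0^\infty\alpha(i\xi)\,\frac{\varepsilon(i\xi)-1}{\varepsilon(i\xi)+1}\,d\xi. \tag{1.1}$$

The physical derivations assume that the solid is a linear medium with a dielectric function, or stop at second order in perturbation theory.

The rigorous theory has mainly dealt with finitely many atoms. Morgan and Simon [MS] obtained an asymptotic expansion of the interaction energy, and Lieb and Thirring [LT] proved a universal attractive upper bound. Anapolitanos and Sigal [AS] established the van der Waals–London law. Anapolitanos [A] allowed the number of atoms to grow together with their separation.

Plates have been described macroscopically. Cornu and Martin [CM] represent the wall by mirror charges and boundary conditions. Anapolitanos, Badalyan and Hundertmark [ABH], whose paper is our starting point, proved the $r^{-3}$ law for the Hamiltonian with instantaneous mirror charges. Olivieri [O] studied retardation for a perfect mirror in a truncated model. In a separate line of work, Cancès and Lewin [CL] and Cancès and Stoltz [CS] derived the permittivity of a crystal within Hartree theory. We know of no derivation of (1.1) for a crystal of interacting electrons and nuclei.

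This article gives one for crystals of closed-shell atoms at small, fixed density. The difficulty is that the dipole interaction between the atoms of the plate is not summable. All length scales contribute to the denominator in (1.1), however small the density is. In addition, the electrons are fermions which tunnel between the atoms, and the surface carries an electric double layer.

We represent the long-range Coulomb force by a Gaussian field, as in [FP]. We expand the rest in polymers using long time steps, an idea taken from Yarotsky [Y]. The result resembles the classical dipole gas, which was treated by renormalization in [GK, BY, D]. From these works we borrow reblocking and extraction, and from Shen [Sh] the use of conditional expectations over boxes. Two features are specific to our argument. Polymer activities are measured only in $L^p$ norms, and the contraction comes from hypercontractivity. The double layer is removed by an exact Gaussian identity. As a result, no analyticity in the electric field is needed.

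Section 2 contains the model and the theorems, and Section 3 the polymer representation. Section 4 collects Gaussian estimates, which Section 5 uses to carry out the renormalization. The theorems are proved in Sections 6 and 7. Two auxiliary arguments are in the appendices.

## 2. Modeling of the problem and main result

### 2.1. Hamiltonian of the plate

We use units in which hydrogen has the Hamiltonian $-\Delta-|x|^{-1}$. Fix $Z\in\mathbb N$ and $a>0$. Let $\mathbb T=(\mathbb R/\ell\mathbb Z)^3$, where $\ell/a$ is a large power of $2$. Let $v$ be the periodic Coulomb potential, $-\Delta v=4\pi(\delta-\ell^{-3})$. The plate is

$$\Lambda=\{x\in\mathbb T:|x_3|<w\},\qquad w\in a\mathbb N,\quad w\le\ell/4.$$

It is tiled by *cells*, the cubes of side $a$ with corners in $a\mathbb Z^3$. A nucleus of charge $Z$ is fixed at the center of each cell, and there are $N=Z|\Lambda|/a^3$ electrons. The Hamiltonian

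$$H=-\sum_{i=1}^N\Delta_i+\sum_{p<p'}q_pq_{p'}\,v(x_p-x_{p'})$$

acts on $\bigwedge^NL^2(\Lambda;\mathbb C^2)$ with Dirichlet conditions on $\partial\Lambda$. The second sum runs over electrons and nuclei, with charges $q_p$. The electrons are not assigned to particular nuclei.

We write $\rho=\sum q_p\delta_{x_p}$ for the charge density, $\mathsf D=\sum q_p(x_p)_3$ for the normal dipole moment, and $\hat H=H-\inf\operatorname{spec}H$. If the ground state $\Psi$ is simple, the response of an observable $V$ at imaginary frequency is

$$\chi_V(\xi)=\Big\langle V\Psi,\frac{2\hat H}{\hat H^2+\xi^2}V\Psi\Big\rangle,\qquad\xi\ge0,$$

where the fraction is set to zero on $\Psi$.

### 2.2. The molecule

Consider a neutral molecule with fixed nuclei. Let $h\ge0$ be its Coulomb Hamiltonian in $\mathbb R^3$ minus its ground state energy. By Zhislin's theorem, $0$ is an isolated eigenvalue. Let $P$ be its eigenprojection and $s_0>0$ the gap. We assume that the ground state is unique up to spin, so that $PAP=\langle A\rangle P$ for spin-independent $A$.

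Let $d$ be the dipole operator and $d^0=\langle d\rangle$. Put $\mathsf m_{kl}(I)=\langle d_k1_I(h)d_l\rangle$ for $I\subset[s_0,\infty)$. This real symmetric matrix measure has a finite first moment. The polarizability is

$$\alpha_{kl}(i\xi)=\int\frac{2s}{s^2+\xi^2}\,\mathsf m_{kl}(ds).$$

We translate the molecule by $x_0=(0,0,w+r)$. As in [ABH], a Dirichlet condition keeps its electrons out of the plate, so they live in $\{w<x_3<\ell-w\}$. If $\rho_{\rm mol}$ is its charge density, the interaction energy is

$$W_{\ell,w}(r)=\inf\operatorname{spec}\big(\hat H+h+\langle\rho_{\rm mol},v*\rho\rangle\big).$$

### 2.3. A binding condition

Let $E_n$ be the ground state energy of $n$ electrons and one nucleus of charge $Z$ in $\mathbb R^3$, with $E_0=0$. We assume that

$$E_Z\text{ is a simple eigenvalue, and for some }\mu>0,\quad E_Z+\mu Z<E_n+\mu n\ \text{ for all }n\ne Z. \tag{2.1}$$

In words, the atom has closed shells and charge transfer between distant atoms costs energy. We prove (2.1) for helium in Section 3.1.

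### 2.4. The main result

**Theorem 2.1.** *Assume (2.1). There is $a_0$ such that the following holds for every $a\ge a_0$. For large $\ell$ and all $w$, the ground state of $H$ is simple. There is a function $\varepsilon(i\xi)$, depending only on $Z$ and $a$, such that*

$$\frac{4\pi}{|\Lambda|}\chi_{\mathsf D}(\xi)\longrightarrow\frac{\varepsilon(i\xi)-1}{\nu+(1-\nu)\varepsilon(i\xi)}\qquad\text{as }\ell\to\infty,\ \frac{2w}\ell\to\nu\in(0,\tfrac12]. \tag{2.2}$$

*Moreover $c\le(1+\xi^2)(\varepsilon(i\xi)-1)\le C$ for some $c,C>0$.*

The right side of (2.2) is the classical response of a dielectric that fills the fraction $\nu$ of a capacitor. So $\varepsilon$ is the permittivity of the material in the usual sense.

**Theorem 2.2 (Lifshitz's law).** *Assume (2.1) and fix a molecule as in Section 2.2. There is $a_1\ge a_0$ such that for every $a\ge a_1$,*

$$r^3\,W_{\ell,w}(r)\longrightarrow-C_3\qquad\text{as }r\to\infty,\ w/r\to\infty,$$

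*uniformly in $\ell\ge4w$. With $\beta(\xi)=\frac{\varepsilon(i\xi)-1}{\varepsilon(i\xi)+1}$, the coefficient is*

$$C_3=\frac1{16\pi}\int_0^\infty(\alpha_{11}+\alpha_{22}+2\alpha_{33})(i\xi)\,\beta(\xi)\,d\xi+\frac{\beta(0)}{16}\big(|d^0|^2+(d_3^0)^2\big)>0. \tag{2.3}$$

**Remark 2.3.** In particular $\lim_{r\to\infty}\limsup_{w\to\infty}|r^3W_{\ell,w}(r)+C_3|=0$, so the plate may be made half-infinite first. For a hydrogen or helium atom in front of a dilute helium crystal, all hypotheses hold and the result is (1.1).

**Remark 2.4.** If $\beta$ were constant, (2.3) would equal $\frac\beta{16}\langle|d|^2+d_3^2\rangle$, the coefficient of [ABH]. By Theorem 2.1, $\beta$ is nonincreasing and tends to zero. Hence mirror charges with the static permittivity strictly overestimate the attraction.

**Remark 2.5.** We obtain neither a value for $a_1$ nor a rate of convergence. Dense crystals, nuclear motion and retardation are not covered.

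## 3. Basic properties of the plate

### 3.1. Proof of (2.1) for helium

**Proposition 3.1.** *Condition (2.1) holds for $Z=2$ with $\mu=2/5$.*

*Proof.* The helium ground state is a positive spatial function times the spin singlet, so it is simple. We have $E_1=-1$. The trial orbital $e^{-27|x|/32}$ gives $E_2\le-729/512$.

For $n\ge3$ we use Bazley's method [B]. Let $p$ project onto the orbital $e^{-|x|}$. Then $-\Delta-2/|x|\ge-\frac14-\frac34p$. Two electrons in this orbital have mean distance $35/16$, so Cauchy–Schwarz gives $|x_i-x_j|^{-1}\ge\frac{16}{35}p_ip_j$. The operator $k=\sum p_i$ takes only the values $0,1,2$. Hence

$$E_n\ge-\frac n4+\min_k\Big(-\frac{3k}4+\frac{16}{35}\binom k2\Big)=-\frac n4-\frac{73}{70}.$$

Thus $E_2+2\mu<-0.62$, while $E_n+\mu n\ge-0.6$ for $n\ne2$. ∎

### 3.2. The short-range Hamiltonian

Let $s_a$ be a smooth radial probability density supported in $|x|\le a/100$, obtained by dilating a fixed one. Put $v_s=|x|^{-1}-s_a*s_a*|x|^{-1}$. By Newton's theorem $v_s$ vanishes for $|x|\ge a/50$, and $(|x|^{-1}-C/a)_+\le v_s\le|x|^{-1}$. Since $v-s_a*s_a*v-v_s$ is constant,

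$$H=\mathcal K+V_{en}+V_{ee}+\tfrac12\|\mathcal E_\rho\|_2^2+\text{const},\qquad\mathcal E_\rho=(4\pi)^{-1/2}\nabla(v*s_a*\rho). \tag{3.1}$$

Here $\mathcal K$ is the kinetic energy, and $V_{en},V_{ee}$ are the attraction and repulsion formed with $v_s$.

The *core* $\mathcal O_x$ of a cell $x$ is the ball of radius $a/4$ around its nucleus. Let $Y$ be a set of cells and $\mathcal O$ an open subset of their union containing their cores. On the fermionic Fock space over $\mathcal O$, with Dirichlet conditions, put

$$H_{\mathcal O}=\mathcal K+V_{en}+V_{ee}+\mu\mathcal N-e_a|Y|.$$

Here $\mathcal N$ is the electron number, and $e_a$ is chosen so that $\inf\operatorname{spec}H_{\mathcal O_x}=0$.

Take a quadratic partition of unity $\theta_0^2+\sum_x\theta_x^2=1$ with gradients $O(1/a)$. Let $\theta_x$ equal $1$ within distance $a/40$ of the nucleus $x$ and vanish beyond $a/20$. Put $\mathcal N_{\rm out}=\sum_i\theta_0^2(x_i)$.

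**Lemma 3.2.** *For large $a$, with constants independent of $a$ and $Y$:*

*(a) $\mathcal K+2V_{en}+V_{ee}+\frac\mu2\mathcal N\ge-C|Y|$, even without the Pauli principle.*

*(b) $H_{\mathcal O_x}$ has a simple real ground state $\Omega_x$ with $Z$ electrons, and a gap of at least $g_0>0$.*

*(c) $H_{\mathcal O}\ge\frac\mu2\mathcal N-C|Y|$ and $H_{\mathcal O}\ge\mu\mathcal N_{\rm out}-Ca^{-2}\mathcal N$.*

*Proof.* (a) For a large fixed $\varrho$, IMS localization gives

$$-\Delta-2Z\sum_xv_s(\cdot-x)\ge-\frac\mu2-C\sum_x1_{|\cdot-x|\le\varrho}.$$

If $n$ electrons lie in one of these balls, their repulsion is at least $n(n-1)/(8\varrho)$. This exceeds $Cn$ up to a constant.

(b) By (a), only boundedly many electron numbers matter. For these, $v_s-|x|^{-1}\to0$ uniformly as $a\to\infty$, and the Dirichlet condition only raises eigenvalues. The claim follows from (2.1), with a cut-off atomic ground state as trial function.

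(c) The first bound follows from (a). For the second, apply the IMS formula in each electron variable and drop the repulsion between different groups. The group at each nucleus contributes at least $0$ by the choice of $e_a$. Each remaining electron feels no attraction and contributes at least $\mu$. ∎

### 3.3. The polymer representation

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb R\times\mathbb T;\mathbb R^3)$ onto the space $\mathcal H$ of spatial gradients. Let $\phi(f)$ be the centered Gaussian field with covariance $\langle f,\Pi f'\rangle$, and call its law $\gamma_0$. Pairings of complex vector fields are bilinear.

For a closed set $X\subset\mathbb R\times\mathbb T$, let $\mathcal H_X$ consist of those $f\in\mathcal H$ with $\operatorname{div}f=0$ outside $X$. Let $\mathcal F_X$ be the $\sigma$-algebra generated by $\phi(f)$, $f\in\mathcal H_X$. We write $F\in\mathcal F_X$ for measurability.

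Cut time into steps of length $t_*$. For step $n$, define a random operator $\mathcal T_n$ by inserting the phase $e^{i\phi(\mathcal E)}$ in the Feynman–Kac formula for $e^{-t_*H_\Lambda}$. Here $\mathcal E(t)=\mathcal E_{\rho(t)}$ is evaluated along the paths. The $\mathcal T_n$ are independent. By (3.1), $\mathcal S=\mathbb E\mathcal T_n$ is a positive multiple of $e^{-t_*H}$ on the $N$-electron space.

To control the ground state we also allow insertions. Let $A_1,\dots,A_T$ be real operators on that space, and let $\Omega=\bigotimes_x\Omega_x$.

A *block* is the product of a closed time step and a closed cube of the lattice $a\mathbb Z^3$. A *polymer* $X$ is a finite connected union of blocks, and $|X|$ is their number. Its neighborhood of width one tenth of a block is $X^*$. For an activity $K$ put

$$\Xi(K)=\sum_{\{X_i\}\text{ disjoint}}\ \prod_iK(X_i).$$

**Proposition 3.3.** *Given $\kappa>0$ and $q<\infty$, there is $t_*$ such that for all large $a$ and all $\|A_n\|\le(\kappa/3)^{|\Lambda|/a^3}$,*

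$$\langle\Omega,(\mathcal T_T+A_T)\cdots(\mathcal T_1+A_1)\Omega\rangle=\Xi(K_0),\qquad|K_0(X)|\le\prod_{B\subset X}\kappa(1+S_B).$$

*Here $K_0(X)\in\mathcal F_{X^*}$, $0\le S_B\in\mathcal F_{B^*}$ and $\|S_B\|_q\le\frac12$. Moreover $\overline{K_0(X)(\phi)}=K_0(X)(-\phi)$.*

*Proof.* It suffices to prove the bounds for a field mollified in time, since the phases converge in $L^2$ for each path. The phase then comes from a purely imaginary potential.

Call a cell *quiet* during a step if no electron visits its part outside the core. Sorting paths by the set $Y$ of cells that are not quiet gives

$$\mathcal T_n=\sum_Y\mathcal R_Y\otimes\bigotimes_{x\notin Y}\mathcal T_{\mathcal O_x},$$

where $\mathcal T_{\mathcal O}$ is the random propagator of $H_{\mathcal O}$. By the short range of $v_s$, $\mathcal R_Y$ factorizes over the components of $Y$. All factors conserve the electron number, so no fermionic signs arise.

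*The bound on $\mathcal R_Y$.* By inclusion–exclusion, $\mathcal R_Y$ is a signed sum of $2^{|Y|}$ operators $\mathcal T_{\mathcal O}$. For fixed $t_*$ and large $a$, a convex combination of the bounds in Lemma 3.2(c) gives

$$H_{\mathcal O}-\tfrac\mu2\mathcal N_{\rm out}-Ct_*^2a^{-2}\mathcal N\ge-|Y|/t_*.$$

Differentiating $\|e^{\mu t\mathcal N_{\rm out}/2}\psi_t\|^2$ along the evolution, we get $\|e^{\mu t_*\mathcal N_{\rm out}/2}\mathcal T_{\mathcal O}\|\le e^{|Y|}$.

Now sort by the set $Y'\subset Y$ of cells that contain, at the end of the step, an electron farther than $a/20$ from the nuclei. If $|Y'|\ge|Y|/54$, the contribution is at most $(2e)^{|Y|}e^{-\mu t_*|Y|/108}$.

Otherwise at least $|Y|/2$ cells of $Y$ do not touch $Y'$. Each of them is visited by a path of diameter at least $a/5$. Let $n_i$ be the number of cells visited by path $i$ if its diameter is that large, and $0$ otherwise. Then $\sum n_i\ge|Y|/2$. For fixed $\lambda$ and $t_*$, free Brownian motion satisfies $\mathbb Ee^{\lambda n_i}\le2$ for large $a$, uniformly in the starting point. Take absolute values, apply Cauchy–Schwarz in the path integral, and use Lemma 3.2(a). The contribution is at most

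$$\sup_{\mathcal N}\ e^{-\mu t_*\mathcal N}\,e^{Ct_*|Y|+\mu t_*\mathcal N/4}\,2^{\mathcal N/2}e^{-\lambda|Y|/4}.$$

Choosing $t_*$, then $\lambda$, then $a$ large gives $\|\mathcal R_Y\|\le(\kappa/3)^{|Y|}$.

*Quiet cells.* Let $P_x$ project onto $\Omega_x$. In charged sectors $\|\mathcal T_{\mathcal O_x}\|\le e^{-g_0t_*}$. In the neutral sector let $S_t=\phi(1_{[0,t]}\mathcal E_\rho)$, viewed as a function of the electron positions, with time counted from the start of the step.

Conjugation by $e^{iS_t}$ removes the random potential and shifts the momenta by $\nabla S_t$. This changes the quadratic form by at most $C\|S_t\|_{C^1}(H_{\mathcal O_x}+1)$ when $\|S_t\|_{C^1}\le1$. The parabolic energy estimate therefore gives

$$\|\mathcal T_{\mathcal O_x}-P_x\|\le e^{-g_0t_*}+C_{t_*}\sup_t\|S_t\|_{C^1}.$$

We have $\|\mathcal E_\rho\|_2\le Ca^{-1/2}$, and each derivative in the positions gains $a^{-1}$. By the inequalities of Sobolev and Doob, the supremum is $O(a^{-1/2})$ in $L^q$.

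*Factorization.* Write $\mathcal T_{\mathcal O_x}=P_x+(\mathcal T_{\mathcal O_x}-P_x)$. Call a block *active* unless it carries $P_x$. A factor $A_n$ makes all plate blocks of step $n$ active. Since $P_x$ has rank one, the matrix element factorizes over the components of the active set. This defines $K_0$ and gives the bound.

Cells enter and leave a component only in the neutral state $\Omega_x$. So the charge of each component is zero at every time, which gives $K_0(X)\in\mathcal F_{X^*}$. The last claim holds because everything except the phase is real. ∎

## 4. Gaussian estimates

### 4.1. Scales

In Sections 4 and 5 we take $a$ and $t_*$ as units of length and time, and rescale vector fields unitarily. Let $n_0=20000$ and $\sigma=1/1000$. Put $R_0=\tau_0=1$ and

$$M_j=2^jM_0,\quad L_j=M_j^{1000},\quad R_{j+1}=L_jR_j,\quad\tau_{j+1}=M_j\tau_j,$$

$$\delta_j=\delta_0R_j^{-5/4},\qquad b_j=R_j^{11/5}L_j^{10}.$$

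Thus $\tau_j=R_j^\sigma$. Up to the end of Section 5.1, constants $C$ are absolute. We choose $M_0$ to be a large power of $2$. Then we choose $\delta_0$ so small that

$$\delta_0R_j^{-1/20}\le L_j^{-200}\quad\text{for all }j. \tag{4.1}$$

This is possible because $\log R_j$ grows quadratically and $\log L_j$ linearly. We assume $\ell\ge100n_0$. When the level $j$ is clear we write $M,L$ for $M_j,L_j$.

Blocks of level $j$ have spatial side $R_j$ and duration $\tau_j$, on a grid anchored at the origin. If $100n_0R_j>\ell$, we call the level *compact* and take all of $\mathbb T$ as the spatial factor of each block. Polymers and $X^*$ are defined at each level as before. A polymer is *small* if $|X|\le n_0$.

A *$j$-box* is the product of an interval and a cube with sides at most $10n_0$ blocks. At a compact level the cube is replaced by $\mathbb T$. For a small polymer $X$ we use two boxes centered at its barycenter:

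- $D_X\supset X^*$ is the $j$-box with sides $3n_0$ blocks.
- $U_X$ is the open $(j+1)$-box with sides half a block of level $j+1$.

The *hull* $\hat X$ of a polymer $X$ is the union of the $(j+1)$-blocks within half a $(j+1)$-block of $X$, in the maximum metric. Cutting a closed walk through $X$ into pieces of length $M/4$ shows that

$$|\hat X|\le81(1+8|X|/M),\qquad|\hat X|\le81\ \text{ if }X\text{ is small}. \tag{4.2}$$

For a box $D$, each $f\in\mathcal H_D$ equals $\Pi\iota_Df$, where $\iota_Df$ is supported in $D$ and $\|\iota_Df\|\le C\|f\|$. Indeed, $\langle f,\nabla u\rangle$ depends only on $u|_D$. By the extension theorem for cubes it is at most $C\|f\|\|\nabla u\|_{L^2(D)}$. We take the lift of minimal norm, which is a gradient on $D$.

### 4.2. Perturbed Gaussian measures

An operator $Q$ is *admissible of level $j$* if it is a finite sum $\sum Q_X$ over small polymers of levels $k\le j$. Each $Q_X=1_{D_X}Q_X1_{D_X}$ must be real and symmetric, with Hilbert–Schmidt norm at most $C\delta_k$. Boxes of one level overlap boundedly, so $\|Q\|\le C\delta_0$.

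Let $\gamma_Q$ be the probability measure proportional to $e^{-\frac12:\langle\phi,Q\phi\rangle:}\gamma_0$. Its covariance is $G=\Pi(1+Q\Pi)^{-1}$. In units of level $j$, and relative to a given center, put

$$\omega(t,x)=(1+|x|)^{1.49}e^{|t|}.$$

**Lemma 4.1.** *$G$ is bounded by $C$ in each norm $\|(1+|x|)^{\pm1.49}e^{\pm|t|}f\|_2$, the two signs being independent.*

*Proof.* The operator $\Pi$ acts pointwise in time and is a Calderón–Zygmund operator in space, uniformly in $\ell$. The weights $(1+|x|)^{\pm2.98}$ belong to the Muckenhoupt class $A_2$, so $\Pi$ is bounded [St, Ch. V]. The weights vary by bounded factors on each $D_X$, so $Q$ has weighted norm at most $C\delta_0$. Now sum the Neumann series. ∎

**Lemma 4.2.** *Let $Q,Q'$ be admissible of level $j$, and center $\omega$ in a $j$-box $D$. Let $\vartheta$ be the density of $\gamma_{Q'}$ with respect to $\gamma_Q$ on $\mathcal F_D$, and put $\eta=\|\omega^{-1}(Q-Q')\omega^{-1}\|_{\rm HS}$. Then*

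$$\|\vartheta\|_q\le e^{Cq\eta^2}\ \text{ if }q\|Q-Q'\|\le c,\qquad\|\vartheta-1\|_2\le C\eta\ \text{ if }\eta\le1.$$

*If $Q-Q'$ has only terms of level $j$, then $\eta\le C\delta_j$. If $Q$ and $Q'$ have the same terms within distance $b_j/2$ of $D$, then $\eta\le CL^{-14}$.*

*Proof.* On $\mathcal H_D$ the covariances differ by $\iota_D^*G(Q'-Q)G'\iota_D$. By Lemma 4.1 this has Hilbert–Schmidt norm at most $C\eta$. Diagonalizing one covariance relative to the other reduces the bounds on $\vartheta$ to one-dimensional Gaussian integrals.

The first bound on $\eta$ holds because $\omega^{-4}$ is summable over blocks. For the second, a $j$-block contains at most $CR_j^3\tau_j$ blocks of any lower level. Hence

$$\eta\le C(R_j^3\tau_j)^{1/2}(b_j/R_j)^{-1.48}\le CL^{-14}.\qquad∎$$

The next lemma supplies the contraction.

**Lemma 4.3.** *Let $Q$ be admissible of level $j$, let $X$ be a small polymer of level $j$, and let $F\in L^2(\mathcal F_{D_X})$. Put $\mathbb E_XF=\mathbb E_Q[F\,|\,\mathcal F_{U_X^c}]$. Then $\mathbb E_XF\in\mathcal F_{\hat X}$, and it involves only the terms of $Q$ supported in $\hat X$. If $F_{<n}$ is the projection of $F$ onto Wiener chaoses of degree less than $n$, then*

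$$\|\mathbb E_XF\|_{M_{j+1}}\le C\|F_{<n}\|_2+C(M^{1/2}L^{-1.49})^n\|F\|_2,\qquad n=1,3.$$

*Proof.* Write $U=U_X$ and $D=D_X$. The orthogonal complement of $\mathcal H_{U^c}$ in $\mathcal H$ is the closure of $\nabla C_c^\infty(U)$, which lies in $\mathcal H_{\hat X}$. The conditional expectation is a ratio of two integrals over this component. Terms of $Q$ whose boxes miss $U$ cancel in the ratio. This proves locality.

Let $g\in\mathcal H_{U^c}$, so that $g$ is spatially harmonic in $U$. On the concentric box of half the size, $|g(t,x)|\le CL^{-3/2}\|g(t,\cdot)\|_2$. If level $j+1$ is compact, $g$ even vanishes there. Outside that box $\omega\ge cL^{1.49}$. Therefore

$$\|1_DGg\|\le C\|\omega^{-1}g\|\le CL^{-1.49}\|g\|.$$

It follows that the product of the projections onto $\mathcal H_{U^c}$ and $\mathcal H_D$, orthogonal for the covariance $G$, has norm at most $CL^{-1.49}$.

On $L^2(\mathcal F_D)$, the operator $\mathbb E_X$ is the second quantization of this product. Nelson's theorem states that the second quantization of an operator of norm at most $(q-1)^{-1/2}$ is a contraction from $L^2$ to $L^q$ [J, Chs. 4, 5]. The bound follows. ∎

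### 4.3. A norm for activities

We will construct measures $\gamma_j=\gamma_{Q^{(j)}}$, where $Q^{(j+1)}-Q^{(j)}$ has only terms of level $j$. An *elementary factor* attached to a $k$-block $B$ is a function $F\in\mathcal F_D$, where $D\supset B$ is a $k$-box, with $\|F\|_{L^{M_k}(\gamma_k)}\le\frac12$.

Let $X$ be a polymer of level $j$. A *monomial in $X$* is a function bounded by $1$, times elementary factors attached to blocks in $X$ of levels at most $j$. At most $C_1$ factors may be attached to one block. Here $C_1-1$ is the maximal number of small polymers containing a block. Put

$$|||F|||_X=\inf\Big\{\sum|c_i|:\ F=\sum c_iF_i\text{ with monomials }F_i\text{ in }X\Big\}.$$

Products of monomials in disjoint polymers satisfy the same restrictions.

**Lemma 4.4.** *Such products have norm at most $1$ in $L^4(\gamma_i)$ for all $i\ge j$.*

*Proof.* Apply Hölder's inequality and Lemma 4.2, with $q=c/\delta_m$, to each change $\gamma_m\to\gamma_{m+1}$. Since $\sum\delta_m$ is small, an elementary factor of level $k$ has norm at most $1$ in $L^{M_k/2}(\gamma_i)$ for every $i\ge k$.

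We use the Gaussian Brascamp–Lieb inequality, see [CDP, Theorem 1]. It states that if orthogonal projections $P_\alpha$ satisfy $\sum P_\alpha/p_\alpha\le1$, and $F_\alpha$ depends only on the range of $P_\alpha$, then $\mathbb E\prod|F_\alpha|\le\prod\|F_\alpha\|_{p_\alpha}$. It extends to infinite dimensions by martingale approximation.

By the lift $\iota_D$, the $G$-orthogonal projection of $g$ onto $\mathcal H_D$ has norm at most $C\|1_DGg\|$. Boxes of one level overlap boundedly. So with $p_\alpha=M_k/8$ we have $\sum P_\alpha/p_\alpha\le C\sum_kM_k^{-1}\le1$. Apply the inequality to the fourth powers of the factors. ∎

We now fix $t_*$ and $a_0$ by Proposition 3.3, with $q=M_0$ and $\kappa=\delta_0/(2M_0)$.

## 5. Renormalization

### 5.1. The plate without sources

Alongside the plate we treat the *bulk system*, in which cells fill all of $\mathbb T$ and $A_n=0$. Its objects carry a superscript $\mathrm b$. *Depth* and *height* mean distance from $\partial\Lambda$ inside and outside $\Lambda$. *Lateral* refers to the directions $x_1,x_2$.

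**Proposition 5.1.** *For every $j$ there are $c_j>0$, an admissible $Q^{(j)}$ with terms of levels below $j$, and activities $K_j$ of level $j$ such that*

$$\mathbb E_0\,\Xi(K_0)=c_j\,\mathbb E_j\,\Xi(K_j).$$

*They have the following properties.*

1. *$K_j(X)\in\mathcal F_{X^*}$, $\overline{K_j(X)(\phi)}=K_j(X)(-\phi)$, and $|||K_j(X)|||_X\le\delta_jM_j^{-|X|}$.*
2. *$K_j(X)=0$ unless $X$ meets $[0,T]\times\overline\Lambda$.*
3. *At noncompact levels, $Q^{(j)}$ and the activities of polymers containing no slice $\{t\}\times\Lambda$ are covariant under $x\mapsto-x$ and under lateral translations by $R_j$. In the bulk system they are covariant under the cubic group and all translations in $R_j\mathbb Z^3$.*
4. *At noncompact levels, $K_j$ and the terms of $Q^{(j)}$ coincide with those of the bulk system at depth $b_j$ or more.*

*Proof.* For $j=0$ this follows from Proposition 3.3 and its construction. We perform the step for the bulk system first and then for the plate.

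**Step 1: extraction.** For small $X$, let

$$J_X=e_X+i\phi(m_X)-\tfrac12:\!\langle\phi,Q_X\phi\rangle\!:$$

be the projection of $K_j(X)$ onto the chaoses of degree at most two of $\gamma_j$. The kernels are lifted to $D_X$. At depth $2b_j$ or more we use $\gamma_j^{\rm b}$ instead, so that $J_X=J_X^{\rm b}$ there. By property 1 and Lemma 4.4, $e_X$, $m_X$ and $Q_X$ are real and of size at most $C\delta_jM^{-|X|}$.

Put $Q=Q^{(j+1)}=Q^{(j)}+\sum Q_X$, $G=G_{j+1}$ and $m=\sum m_X$. For a scalar function $u$ write

$$[u]=\phi\big((1+Q)\nabla u\big),\qquad\text{so that}\qquad\mathbb E_{j+1}\,[u]\,\phi(f)=\langle\nabla u,f\rangle. \tag{5.1}$$

The linear term $m$ contains the double layer of the surface. The next lemma says that its potential is small. We use units of level $j$, and put $b=b_j/R_j$ and $\|g\|_*=\sup_B\|g\|_{L^2(B)}$.

**Lemma 5.2.** *There are real $u,g$ with $\phi(m-g)=[u]$ and*

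$$\|g\|_*\le L^{-10}\delta_j,\qquad\|\nabla u\|_*\le L^2\delta_j,\qquad\|u\|_*\le L^{-100}.$$

*In the bulk system, or if level $j+1$ is compact, $g=0$. If level $j+1$ is not compact, $u$ and $g$ have the symmetries in property 3. In that case, for the plate, $g=0$ and $\nabla u=\nabla u^{\rm b}$ at depth $10b$ or more, and $g=\nabla u=0$ at height $2M$ or more.*

*Proof.* If level $j+1$ is compact, take $\nabla u=Gm$. The torus has side at most $CL$, so Lemma 4.1, Poincaré's inequality and (4.1) suffice.

Otherwise consider vector fields that are odd and laterally $1$-periodic. On a lateral Fourier mode $p\ne0$, the operator $\Pi$ is a constant matrix plus a convolution in $x_3$ with kernel $O(|p|e^{-|p||x_3|})$. On the mode $p=0$ it is multiplication by $e_3\otimes e_3$, because odd fields have mean zero. The Neumann series gives:

(A) For such a field $f$, $\|Gf\|_{L^2(B)}\le Ce^{-\operatorname{dist}(B,\operatorname{supp}f)}\|f\|_*$, with the distance taken in $x_3$.

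Next suppose $\operatorname{div}f=0$ in a slab centered at $x_3=0$ or at $x_3=\ell/2$. There the planar mean of $f_3$ is constant and odd, hence zero. If $\zeta(x_3)$ is an even cutoff equal to $1$ outside the slab, then $\zeta f-\nabla_\parallel\Delta_\parallel^{-1}(\zeta'f_3)$ has the same divergence as $f$. This gives:

(B) Without changing $\Pi f$, we can make $f$ vanish in such a slab, apart from a boundary layer of unit width. The norm $\|f\|_*$ grows by at most a factor $C$.

In the bulk system take $\nabla u^{\rm b}=G^{\rm b}m^{\rm b}$ with $u^{\rm b}$ of mean zero. It is periodic in all three directions, and (A) gives $\|u^{\rm b}\|_*+\|\nabla u^{\rm b}\|_*\le C\delta_j$.

For the plate, let $u_1$ be $u^{\rm b}$ cut off at depth $b$. (If the plate is less than $10b$ deep, put $u_1=0$ and omit all operations in its interior.) The field $m-(1+Q)\nabla u_1$ is divergence free beyond depth $3b$ and vanishes beyond height $C$. By (B) it has the same projection as a field $f$ supported between depth $3b+1$ and height $C$, with $\|f\|_*\le C\delta_j$.

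Put $\nabla u_2=Gf$. By (A), this gradient decays exponentially away from that zone. Modify $u_2$ at distance $M$ from the zone to obtain an even function $u_3$ which depends only on $t$ in each of the two regions beyond distance $M+1$. Then $\|\nabla(u_2-u_3)\|_*\le Ce^{-M}\delta_j$.

The field $(1+Q)\nabla(u_2-u_3)$ has the same divergence as $f-(1+Q)\nabla u_3$. So it is divergence free beyond distance $M+C$ from the zone. Let $g$ be the result of applying (B) to it, and put $u=u_1+u_3$. After subtracting a function of $t$, we have $\|u\|_*\le Cb\delta_j\le L^{-100}$ by (4.1). ∎

We continue the proof of Proposition 5.1. For each single block $B$, subtract $i\phi(1_Bg)$ from $J_B$. Then $e^{\sum J_X}\gamma_j$ is a positive multiple of $e^{i[u]}\gamma_{j+1}$. Write

$$\Xi(K_j)=e^{\sum J_X}\ \Xi(K_j)\prod_X\big(1+(e^{-J_X}-1)\big)=e^{\sum J_X}\,\Xi(K').$$

To define $K'$, expand the product, and call the factors $K_j(X)$ and $e^{-J_X}-1$ *objects*. For a polymer $Y$ of level $j+1$, $K'(Y)\in\mathcal F_Y$ is the sum of all products of objects whose hulls have union $Y$. In each product, the polymers carrying $K_j$ must be disjoint.

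**Step 2: removal of the linear term.** Let $\zeta_Y$ be a fixed Lipschitz function of the distance to $Y$. It equals $1$ within $1/50$ of a $(j+1)$-block and vanishes beyond $1/25$. Let $\bar u_Y(t)$ be the mean of $u(t,\cdot)$ over the spatial projection of $Y$. Put

$$u_Y=\zeta_Y(u-\bar u_Y),\qquad\Theta_Y=\;:\!e^{i[u_Y]}\!:\ \in\mathcal F_{Y^*},$$

with Wick ordering relative to $\gamma_{j+1}$.

Let the $Y_i$ be disjoint. Then $u-\sum u_{Y_i}$ depends only on $t$ near each $Y_i$. By (5.1), $[u]-\sum[u_{Y_i}]$ is uncorrelated with all the spaces $\mathcal H_{Y_i}$, and the $[u_{Y_i}]$ are mutually uncorrelated. The conditional expectation of a Wick exponential is the Wick exponential of the projection. Hence

$$\mathbb E_{j+1}\Big[:\!e^{i[u]}\!:\prod_iK'(Y_i)\Big]=\mathbb E_{j+1}\prod_iK'(Y_i)\Theta_{Y_i}. \tag{5.2}$$

On each $(j+1)$-block, $\|\nabla u_Y\|_2\le L^{-17}$. Splitting $[u_Y]$ into one term per block gives

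$$|||\Theta_Y|||_Y\le C^{|Y|},\qquad|||\Theta_Y-1|||_Y\le L^{-16}\ \text{ if }|Y|\le81. \tag{5.3}$$

**Step 3: conditional expectations.** For small $X$ put $F_X=K_j(X)-J_X$. Define $\operatorname{Rem}$ and $K_{j+1}$ by

$$K'(Y)\Theta_Y=\sum_{\hat X=Y}F_X+\operatorname{Rem}(Y),\qquad K_{j+1}(Y)=\sum_{\hat X=Y}\mathbb E_XF_X+\operatorname{Rem}(Y).$$

In a product over disjoint polymers, the factors of the other polymers are $\mathcal F_{U_X^c}$-measurable. We may therefore replace $F_X$ by $\mathbb E_XF_X$, one polymer at a time. This proves the identity in the proposition.

Measurability, reality and properties 2–4 are preserved, by the construction and Lemmas 4.3 and 5.2. For property 2, note that $u$ and $g$ vanish at times when $m$ and $Q$ do.

**Step 4: estimates.** In any one term, a $(j+1)$-block receives at most one elementary factor. A $j$-block receives at most one new factor for each small polymer containing it. So the limit $C_1$ is respected.

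By hypercontractivity, an object on $X$ has norm at most $CM\delta_jM^{-|X|}$, and $|||e^{-J_X}-1+J_X|||\le CM^2\delta_j^2$. Multiply the norm of each object by $(CM)^{|\hat X|}$. This pays for $M_{j+1}^{|Y|}$, for (5.3), and for a spare factor $e^{2|Y|}$. By (4.2) the multiplier is at most $M^{82+|X|/4}$.

At most $C^n$ polymers of size $n$ contain a given block. Hence the weighted norms of all objects meeting a $(j+1)$-block sum to at most $L^4\delta_j$. The contributions to $M_{j+1}^{|Y|}|||\operatorname{Rem}(Y)|||_Y$ are as follows.

- Single objects that are not small give at most $L^4M^{-n_0/2}\delta_j=L^{-6}\delta_j$.
- Two or more objects give at most $e^{-2|Y|}\sum_{n\ge2}(L^4\delta_j|Y|)^n/n!\le L^8\delta_j^2$.
- The terms $F_X(\Theta_Y-1)+(e^{-J_X}-1+J_X)\Theta_Y$ give at most $L^{-6}\delta_j$.

It remains to bound $\mathbb E_XF_X$. Apart from the term containing $g$, $F_X$ is orthogonal to polynomials of degree two for $\gamma_j$ or $\gamma_j^{\rm b}$. By Lemma 4.2 and property 4, the density $\vartheta$ of $\gamma_{j+1}$ relative to that measure on $\mathcal F_{D_X}$ has $\|\vartheta-1\|_2\le CL^{-14}$. Test $F_X$ against such a polynomial and use Hölder's inequality with exponents $4,4,2$. This gives $\|(F_X)_{<3}\|_{L^2(\gamma_{j+1})}\le CL^{-10}\delta_j$.

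There are at most $CL^3M$ small $X$ with a given hull. By Lemma 4.3,

$$M_{j+1}^{|Y|}\sum_{\hat X=Y}|||\mathbb E_XF_X|||_Y\le CM^{82}L^3\big(L^{-10}+M^{3/2}L^{-4.47}\big)\delta_j\le CL^{-1.38}\delta_j.$$

The total is less than $L^{-5/4}\delta_j=\delta_{j+1}$. ∎

**Corollary 5.3.** *The ground state $\Psi$ of $H$ is simple, and $\langle\Psi,\Omega\rangle\ne0$.*

*Proof.* For fixed $\ell$ and $T$, properties 1 and 2 give $\mathbb E_j\Xi(K_j)\to1$. Hence

$$\langle\Omega,(\mathcal S+A_T)\cdots(\mathcal S+A_1)\Omega\rangle>0$$

for all $T$ and all sufficiently small real $A_n$. Suppose $\Omega$ is orthogonal to the ground space, and let $\Psi$ be a real ground state. Take $A_1=z|\Psi\rangle\langle\Omega|$, $A_T=-A_1^*$ and no other insertions. Then the expression is negative for large $T$, a contradiction.

If the ground space had dimension at least two, take every $A_n$ to be the same small generator of rotations in a real plane of ground states containing the projection of $\Omega$. Then the expression takes negative values for some large $T$, again a contradiction. ∎

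### 5.2. External sources

A *profile of range $r\ge1$* is a real vector field on $\mathbb T$ supported in a ball of radius $10r$. If $r\ge10$, its support must also have height at least $r/10$. A *source* is a profile times a complex function of time supported in $[1,T-1]$. For a source, $\|f\|_{(k)}$ denotes the supremum of its $L^2$ norms over the time intervals of level $k$. From now on constants may depend on $M_0$ and $t_*$.

Put $\mathcal Z(f)=\mathbb E_0[e^{i\phi(f)}\Xi(K_0)]$ and $G_\infty=\lim G_k$. Note that $\|G_\infty-G_k\|\le C\delta_k$.

**Proposition 5.4.** *If $f$ is a source of range $r$ with $\|f\|_{(0)}\le cr^{-\sigma}$, then $\mathcal Z(f)\ne0$ and*

$$\Big|\log\Big|\frac{\mathcal Z(f)}{\mathcal Z(0)}\Big|+\frac12\operatorname{Re}\langle f,G_\infty f\rangle\Big|\le\frac{CT}r.$$

*Proof.* Let $x_0$ be the center of the ball. Let $j$ be the largest index with $10^4n_0R_j\le r$, or $j=0$ if there is none.

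*Moving the source outwards.* We construct $f_k$ and $u_k'$ with

$$\phi(f_k)=\phi(f_{k+1})+[u_k'],\qquad\|f_k\|_{(k)}\le L_k^{-20}.$$

For $k\le j+1$ take $f_{k+1}=f_k=f$ and $u_k'=0$. The bound holds because $\tau_{j+2}^{1/2}L_{j+2}^{20}\le Cr^\sigma$.

For $k\ge j+2$, $f_k$ will be supported within $50R_k$ of $x_0$. Let $\nabla u''=G_{k+1}f_k$. If level $k+1$ is compact, take $u_k'=u''$ and $f_{k+1}=0$. Otherwise normalize $u''$ to have mean zero on the shell $10R_{k+1}\le|x-x_0|\le20R_{k+1}$. Obtain $u_k'$ by cutting it off across this shell.

The field $(1+Q)\nabla(u''-u_k')$ is divergence free unless $9R_{k+1}\le|x-x_0|\le21R_{k+1}$. Let $f_{k+1}$ be the lift of its projection to the cube of side $42R_{k+1}$. Lemma 4.1, with weight $(1+|x|)^{1.49}e^{-|t|}$, gives

$$\|f_{k+1}\|_{(k+1)}\le CM^{1/2}L^{-1.49}\|f_k\|_{(k)}\le L_{k+1}^{-20}.$$

In units of level $k$, both $u_k'$ and $\nabla u_k'$ have norm at most $CL^{-19}$ per time interval.

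*The modified steps.* We construct, with the same measures $\gamma_k$ as before,

$$\mathcal Z(f)=\tilde c_k\,\mathbb E_k\big[:\!e^{i\phi(f_k)}\!:\,\Xi(\tilde K_k)\big].$$

There are three changes.

- In Step 1 we extract $J_X+\tilde e_X$, where $\tilde e_X=\mathbb E_{k+1}(\tilde K_k(X)-K_k(X))$.
- In Step 2 we replace $u$ by $u+u_k'$ and multiply $\Theta_Y$ by $e^{-\langle f_{k+1},\nabla u_Y\rangle}$. The proof of (5.2) applies with the additional term $\phi(f_{k+1})$ in the Wick exponentials, and (5.3) remains true.
- In Step 3 we apply $\mathbb E_X$ only if $\operatorname{div}f_{k+1}=0$ in $U_X$.

Comparing Wick orderings, we find $\tilde c_0=e^{-\frac12\langle f,G_0f\rangle}$ and

$$\frac{\tilde c_{k+1}/\tilde c_k}{c_{k+1}/c_k}=\exp\Big(\sum_X\tilde e_X+\frac12\langle f_k,(G_k-G_{k+1})f_k\rangle-\langle f_k,\nabla u\rangle\Big), \tag{5.4}$$

with $u$ from Lemma 5.2.

We have $\tilde K_k(X)=K_k(X)$ unless $X$ comes within $50R_k$ of the support of the profile. For $k\le j$, no small polymer with nonzero activity does so, by property 2. So $\tilde K_k$ obeys the same bound as $K_k$ for these $k$.

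For all $k$ it obeys that bound with $L_k^{12}\delta_k$ in place of $\delta_k$. Indeed, each of the steps $k=j,j+1$ loses at most a factor $L^4$. For $k\ge j+2$, the unmodified $F_X$ contribute at most $L^4\delta_k$, with or without $\mathbb E_X$. There are at most $CM$ modified small polymers with a given hull. For these $\mathbb E_X$ is applied, since $U_X$ lies inside the shell. Their modification has mean zero, so Lemma 4.3 with $n=1$ yields the factor $CM^{83}L^{-1.49}\le L^{-1.4}$. The remainder is estimated as in Step 4.

For $k<j$ the first and third terms in (5.4) vanish, and the second telescopes. For $k\ge j$ the exponent is at most $CL_k^{20}\delta_kT$, and these bounds sum to at most $CT/r$. Finally, $f_k=0$ for large $k$ and $\mathbb E_k\Xi(\tilde K_k)\to1$. ∎

## 6. Proof of Theorem 2.1

### 6.1. The response of the plate

We return to physical time. For a profile $f$ put $V(f)=\langle f,\mathcal E_\rho\rangle$. This is the interaction of the smeared charge of the plate with the charge density $-(4\pi)^{-1/2}\operatorname{div}f$. It is a bounded operator for fixed $\ell$.

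For $V=V(f)$ let $\langle V\rangle$ be its ground state expectation, and put

$$\Gamma_V(t)=\langle V\Psi,e^{-|t|\hat H}V\Psi\rangle-\langle V\rangle^2.$$

The Fourier transform of $\Gamma_V$ is $\chi_V$. Let $\mathcal U(\eta)$ be the propagator of $\partial_t=-(\hat H+\eta(t)V)$ over an interval of length $T$. Let $\|\eta\|_*$ be the supremum of the $L^2$ norms of $\eta$ over unit intervals. The notation $O_\ell(1)$ means bounded as $T\to\infty$.

**Proposition 6.1.** *Let $f$ have range $r$ and $\|f\|_2=1$. Let $\eta$ be complex with $\|\eta\|_*\le cr^{-\sigma}$, and let $\lambda$ be real with $|\lambda|\le cr^{-\sigma}$. With constants independent of $a,\ell,w$, we have $|\langle V\rangle|\le Ce^{-cr}$, $\chi_V\le C$, and*

$$\big|\langle\eta,\Gamma_V*\eta\rangle-\langle\eta f,(\Pi-G_\infty)\eta f\rangle\big|\le Cr^{-1/2}T\|\eta\|_*^2+O_\ell(1), \tag{6.1}$$

$$\log\|\mathcal U(\eta)\|\le\operatorname{Re}\Big(-\langle V\rangle\!\int\!\eta+\frac12\langle\eta,\Gamma_V*\eta\rangle\Big)+CT(r^\sigma\|\eta\|_*)^3+O_\ell(1), \tag{6.2}$$

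$$\inf\operatorname{spec}(\hat H+\lambda V)=\lambda\langle V\rangle-\tfrac12\lambda^2\chi_V(0)+O\big((r^\sigma|\lambda|)^3\big). \tag{6.3}$$

*In particular, every profile of range $r$ satisfies*

$$\pm V(f)\le Cr^\sigma\|f\|_2\,(\hat H+1). \tag{6.4}$$

*Proof.* Use insertions only in the first and last step. Gaussian integration gives

$$\mathcal Z(\eta f)=\text{const}\cdot e^{-\frac12\langle\eta f,\Pi\eta f\rangle}\langle\Omega_1,\mathcal U(\eta)\Omega_2\rangle.$$

Here $\Omega_1,\Omega_2$ are arbitrary real vectors in a small ball around $\mathcal S\Omega$, whose radius depends on $\ell$ but not on $T$. By Proposition 5.4, the function

$$z\mapsto\log\frac{\langle\Omega_1,\mathcal U(z\eta)\Omega_2\rangle}{\langle\Omega_1,\mathcal U(0)\Omega_2\rangle}-\frac{z^2}2\langle\eta f,(\Pi-G_\infty)\eta f\rangle$$

is analytic for $|z|\|\eta\|_*\le c'r^{-\sigma}$, with real part at most $CT/r$. By the Borel–Carathéodory inequality, its $n$th Taylor coefficient is at most $CTr^{-1}(r^\sigma\|\eta\|_*/c')^n$.

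For fixed $\ell$ the ground state is simple and isolated, and it overlaps $\Omega_1$ and $\Omega_2$. So the Dyson series identifies the first two coefficients of the logarithm as $-\langle V\rangle\int\eta$ and $\frac12\langle\eta,\Gamma_V*\eta\rangle$, up to $O_\ell(1)$.

This gives (6.1). Polarization in $\Omega_1,\Omega_2$ gives (6.2). Taking $\eta$ constant and $T\to\infty$ gives $|\langle V\rangle|\le C$, $\chi_V(\xi)\le\chi_V(0)\le C$ and (6.3). Then (6.4) follows by taking $\lambda=\pm cr^{-\sigma}$.

Finally, the mean potential of the plate is harmonic in the vacuum. It is even and laterally periodic, because $\Psi$ is simple. Its gradient at height one lattice spacing is bounded, by the bound on $\langle V\rangle$ for range $1$. Its planar mean is affine and even, hence constant, and its other Fourier modes decay exponentially. This gives $|\langle V\rangle|\le Ce^{-cr}$. ∎

### 6.2. Homogenization

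Fix a level $k$, and let $Q^{\rm b}=Q^{(k),\rm b}$, which is periodic in space. For a spatially constant field $e\in L^2(\mathbb R;\mathbb R^3)$, solve the periodic cell problem

$$(1+Q^{\rm b})(e+\nabla\psi[e])=\mathsf e\,e+\operatorname{curl}\psi'[e].$$

Here $\mathsf e\,e$ is the spatial mean of the left side, and $\psi[e],\psi'[e]$ have mean zero.

By cubic symmetry, $\mathsf e$ acts on all three components as the same self-adjoint operator on $L^2(\mathbb R)$. We have $\|\mathsf e-1\|\le C\delta_0$. The same bound holds with the weights $e^{\pm|t-t'|/\tau_k}$, as in Lemma 4.1. Hence

$$\mathsf B=(\mathsf e-1)(\mathsf e+1)^{-1}$$

decays exponentially in time and is bounded in $\|\cdot\|_*$. It does not depend on $w$. Let $\bar G$ be defined like $G$, with $Q$ replaced by $(\mathsf e-1)1_\Lambda$.

**Lemma 6.2.** *For sources $f$ of large range $r$, and plates of thickness at least $cr$,*

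$$|\langle f,(G_\infty-\bar G)f\rangle|\le(C\delta_k+C_kr^{-1/2})\|f\|_2^2.$$

*Proof.* Let $\nabla\bar u=\bar Gf$. The spectral theorem for $\mathsf e$ turns this into a family of scalar transmission problems with flat interfaces and no sources within $r/10$ of the plate. Their standard regularity estimates give

$$\|\nabla^2\bar u\|_{L^2(\mathbb R\times\Lambda)}\le Cr^{-1}\|f\|,\qquad\|\nabla\bar u\|_{L^2(\operatorname{dist}(x,\partial\Lambda)\le4b_k)}\le C_kr^{-1/2}\|f\|.$$

We use the classical two-scale expansion [JKO]. Let $\zeta_B$ be a periodic partition of unity adapted to the spatial cubes of level $k$. Let $e_B(t)$ be the mean of $\nabla\bar u$ on $B$. Summing over cubes of depth at least $2b_k$, put $u=\bar u+\sum\zeta_B\psi[e_B]$ and

$$g=(1+Q^{(k)})\nabla u-\big(1+(\mathsf e-1)1_\Lambda\big)\nabla\bar u-\operatorname{curl}\sum\zeta_B\psi'[e_B].$$

Far out in the vacuum $g=0$. On a deep cube, property 4 and the cell problem show that $g$ would vanish if $\nabla\bar u$ were spatially constant nearby. By Poincaré's inequality and the two bounds above, $\|g\|\le C_kr^{-1/2}\|f\|$.

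Now $G_kg=\nabla u-G_kf$, and $\nabla u=\bar Gf$ on the support of $f$. Together with $\|G_\infty-G_k\|\le C\delta_k$, this proves the lemma. ∎

### 6.3. The dielectric function

Fix $\xi$ and let $\eta_\xi=\cos\xi t$ on the time interval of the source. By Appendix A, the limit

$$\beta_k(\xi)=\lim_{\ell,T\to\infty}\langle\eta_\xi,\mathsf B\eta_\xi\rangle/\|\eta_\xi\|_2^2 \tag{6.5}$$

exists.

**A uniform field.** Take the profile $f=f(x_3)e_3$, constant on the middle half of the vacuum and zero elsewhere, with mean $\bar f$ over $\mathbb T$. Then $V(f)=-\sqrt{4\pi}\,\bar f\,\mathsf D$. With $\nu=2w/\ell$, solving the one-dimensional problem gives

$$\langle\eta'f,(\Pi-\bar G)\eta f\rangle=|\Lambda|\bar f^2\,\langle\eta',\Phi_\nu(\mathsf e)\eta\rangle,\qquad\Phi_\nu(\mathsf e)=\frac{\mathsf e-1}{\nu+(1-\nu)\mathsf e}.$$

Combine this with Lemma 6.2 and the polarized form of (6.1). If $\eta,\eta'$ satisfy $\|\cdot\|_2^2\le CT$ and $\|\cdot\|_*\le C_k$, then

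$$\limsup_{\ell\to\infty}\limsup_{T\to\infty}\frac1T\Big|\frac{4\pi}{|\Lambda|}\langle\eta',\Gamma_{\mathsf D}*\eta\rangle-\langle\eta',\Phi_\nu(\mathsf e)\eta\rangle\Big|\le C_\nu\delta_k. \tag{6.6}$$

First let $\nu=\frac12$, so that $\Phi_\nu(\mathsf e)=2\mathsf B$. Take $\eta=\eta'=\eta_\xi$ and let $k\to\infty$. This shows that $2\pi\chi_{\mathsf D}(\xi)/|\Lambda|$ and $\beta_k(\xi)$ converge to a common limit $\beta(\xi)\in[0,C\delta_0]$. We define $\varepsilon=(1+\beta)/(1-\beta)$.

Still with $\nu=\frac12$, take $\eta=\eta_\xi$ and let $\eta'$ be the restriction of $(\mathsf B-\beta(\xi))\eta_\xi$ to the time interval. Up to boundary terms, $\Gamma_{\mathsf D}*\eta_\xi=\chi_{\mathsf D}(\xi)\eta_\xi$. So (6.6) gives $\|(\mathsf B-\beta(\xi))\eta_\xi\|_2^2\le C\delta_kT$ in the same limit.

For any $\nu$, $\Phi_\nu(\mathsf e)$ is a Lipschitz function of $\mathsf B$. Hence $\eta_\xi$ is also an approximate eigenvector of $\Phi_\nu(\mathsf e)$, with eigenvalue $\Phi_\nu(\varepsilon(i\xi))$. Inserting this in (6.6) and letting $k\to\infty$ proves (2.2).

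The sum rule $\langle\mathsf D\Psi,\hat H\mathsf D\Psi\rangle=N$ gives $\beta(\xi)\le C/\xi^2$. The lower bound $\beta(\xi)\ge c/(1+\xi^2)$ is proved in Appendix B. With Corollary 5.3, this proves Theorem 2.1. ∎

**A dipole.** We record a second consequence for Section 7. Let $\tilde s_r$ be a smooth radial probability density of radius $r/4$ centered at $x_0$. For $e\in\mathbb R^3$ put $f_e=\sqrt{4\pi}\,\tilde s_re$, so that $\|f_e\|_2=C|e|r^{-3/2}$. By Newton's theorem,

$$V_e:=V(f_e)=e\cdot\nabla(v*\rho)(x_0).$$

We evaluate $\Pi-\bar G$ on $f_e$ by a lateral Fourier expansion. A mode $p\ne0$ is reflected at the near face with coefficient $\mathsf B$, and contributes

$$2\pi\ell^{-2}|p|e^{-2|p|r}\big((e\cdot p/|p|)^2+e_3^2\big)\mathsf B+O(\ell^{-2}|p|e^{-|p|w}).$$

The error accounts for the other face. The zero mode contributes $O(\ell^{-3})$. As $w/r\to\infty$ the sum is $(8r^3)^{-1}(|e|^2+e_3^2)\mathsf B+o(r^{-3})$ in operator norm. By (6.1), Lemma 6.2 and (6.5),

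$$r^3\chi_{V_e}(\xi)\longrightarrow\frac{|e|^2+e_3^2}8\,\beta(\xi)\qquad\text{as }r\to\infty,\ w/r\to\infty. \tag{6.7}$$

The left side is uniformly bounded, by Proposition 6.1.

## 7. Proof of Theorem 2.2

We have not shown that the gap of the plate is uniform in $\ell$. The following lemma replaces that information. It says that all low-energy states of the plate respond like the ground state.

**Lemma 7.1.** *Let $V=V(f)$, where $f$ has large range $r$ and $\|f\|_2=1$. For $s\ge s_0$ put $c_s=\int_0^\infty e^{-st}\Gamma_V(t)\,dt$. Then*

$$\pm\big(V(\hat H+s)^{-1}V-c_s\big)\le Cs\,r^{-1/20}(1+r\hat H).$$

*Proof.* Put $\lambda=r^{-1/4}$ and $t_0=r^{1/10}$. Let $z\in\{\pm\lambda,\pm i\lambda\}$ and $0\le u\le r^{1/100}$, and consider

$$A=e^{-t_0\hat H}e^{-u(\hat H+zV)}e^{-t_0\hat H}.$$

The operator $(A^*A)^n$ is a propagator whose source consists of pulses separated by $2t_0$. Since $\Gamma_V$ is positive and decreasing, $\sum_{m\ge1}\Gamma_V(2mt_0)\le C/t_0$. Apply (6.2) and let $n\to\infty$:

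$$\|A\|\le1+z^2\int_0^u(u-t)\Gamma_V(t)\,dt+C\lambda^2\big(u^2/t_0+t_0\lambda r^{3\sigma}\big).$$

The last bracket is $O(r^{-1/20})$. Integrate against $se^{-su}\,du$. The range $u>r^{1/100}$ is negligible by (6.4). We obtain

$$\big\|s\,e^{-t_0\hat H}(\hat H+s+zV)^{-1}e^{-t_0\hat H}\big\|\le1+z^2c_s/s+C\lambda^2r^{-1/20}.$$

Take the expectation in a unit vector $\Phi$ with energy $E=\langle\Phi,\hat H\Phi\rangle$, and average over $\pm z$. Put $\Phi'=s(\hat H+s)^{-1}e^{-t_0\hat H}\Phi$. By (6.4) and the resolvent expansion, the average equals

$$1+\frac{z^2}s\langle V\Phi',(\hat H+s)^{-1}V\Phi'\rangle+O(t_0E+\lambda^4r^{4\sigma}).$$

Since $z^2$ can have either sign, the inner product differs from $c_s$ by at most $Cs(r^{-1/20}+r^{3/5}E)$.

Finally, $\|(\hat H+1)^{1/2}(\Phi'-\Phi)\|^2\le Ct_0E$. By (6.4), replacing $\Phi'$ by $\Phi$ costs at most $Cr^{2\sigma}(t_0E(1+E))^{1/2}\le Cr^{-1/20}(1+rE)$. ∎

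*Proof of Theorem 2.2.* Let $y$ denote the positions of the molecular electrons relative to $x_0$.

**Step 1: the electrons stay with the molecule.** Replace $v$ by $s_a*s_a*v$ in the interaction between molecule and plate, and call the result $\mathcal V(y)$. The difference is an electron–electron repulsion. It is nonnegative, and it vanishes unless a molecular electron is within $a/50$ of the plate.

Join each unit charge of the molecule to one fixed point in the middle of the vacuum by a chain of steps. Use boundedly many steps of each length $2^na$, at a height comparable to their length, or at height $O(a)$ if $n=0$. By Newton's theorem, the pair of opposite charges forming a step can be smeared on the scale of the step. It is then represented by a profile of range $O(2^n)$ and norm at most $C(2^na)^{-1/2}$. By neutrality and (6.4),

$$\pm\mathcal V(y)\le Ca^{-1/2}(\hat H+1)\quad\text{for all }y.$$

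Choose $a_1$ so that this coefficient is less than $\min(s_0,1)/4$. From now on $a\ge a_1$ is fixed and constants may depend on it.

For $|y|\le r^\sigma$, Newton's theorem and Taylor's formula give

$$\mathcal V(y)=V(f_{d(y)}+f_y'),\qquad\|f_y'\|_2\le Cr^{-5/2+2\sigma}, \tag{7.1}$$

where $f_y'$ has range comparable to $r$.

A cut-off product trial state shows $W\le o(1)$. On functions supported at large $|y|$ the total Hamiltonian is at least $s_0/2$. By Agmon's estimate it has a ground state which decays exponentially in $y$, uniformly in $r,\ell,w$.

The same holds if the molecular electrons move in all of $\mathbb R^3$ and the interaction is $\mathcal V1_{|y|\le r^\sigma}$. The two operators agree on $|y|\le r^\sigma$, so their ground state energies differ by $O(r^{-10})$. We work with the second operator and again write $\mathcal V$ for its interaction. By (6.4),

$$\pm\mathcal V\le\kappa_r(\hat H+1),\qquad\kappa_r=Cr^{-3/2+2\sigma}. \tag{7.2}$$

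**Step 2: the terms of the Feshbach map.** Put $P^\perp=1-P$ and $H_0=\hat H+h$. We have $P\mathcal VP=P\bar V$, where $\bar V=V(f_{d^0}+f')$ and $\|f'\|_2\le Cr^{-5/2+2\sigma}$. By (6.3) and (6.7),

$$\inf\operatorname{spec}(\hat H+\bar V)=-\frac{\beta(0)}{16r^3}\big(|d^0|^2+(d_3^0)^2\big)+o(r^{-3}). \tag{7.3}$$

The same holds with $\hat H$ multiplied by $1+o(1)$.

Next let $\mathcal B=P\mathcal VP^\perp H_0^{-1}P^\perp\mathcal VP$. Write $V_k$ for $V_e$ with $e$ the $k$th basis vector. By (7.1) and (6.4), on the range of $P$ and in the sense of forms,

$$\mathcal B=\sum_{k,l}\int V_k(\hat H+s)^{-1}V_l\ \mathsf m_{kl}(ds)+O(r^{-7/2})(\hat H+1).$$

The measure $\mathsf m$ is symmetric with finite first moment. So Lemma 7.1 and polarization give

$$\pm(\mathcal B-\bar c)\le Cr^{-3-1/20}(1+r\hat H), \tag{7.4}$$

where $\bar c$ is the corresponding integral of the numbers $c_s$. To evaluate $\bar c$ we use

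$$\frac1{s+s'}=\frac1{2\pi}\int_0^\infty\frac{2s}{s^2+\xi^2}\,\frac{2s'}{s'^2+\xi^2}\,d\xi.$$

With (6.7) and dominated convergence, this yields

$$r^3\bar c\longrightarrow\frac1{16\pi}\int_0^\infty(\alpha_{11}+\alpha_{22}+2\alpha_{33})(i\xi)\,\beta(\xi)\,d\xi. \tag{7.5}$$

**Step 3: conclusion.** On the range of $P^\perp$ we have $H_0\ge s_0$. So (7.2) gives $\pm P^\perp\mathcal VP^\perp\le C\kappa_rH_0P^\perp$. Complete the square in $P^\perp\Phi$ and use (7.4). For every unit vector $\Phi$,

$$\langle\Phi,(H_0+\mathcal V)\Phi\rangle\ge\big\langle P\Phi,\big((1-Cr^{-2})\hat H+\bar V-\bar c\big)P\Phi\big\rangle-o(r^{-3}).$$

By (7.3) and (7.5), this is at least $-C_3r^{-3}-o(r^{-3})$.

For the upper bound, let $\Phi_0$ be the product of a molecular ground state and a ground state of $\hat H+\bar V$. By (7.2), $\langle\Phi_0,\hat H\Phi_0\rangle\le C\kappa_r$. The trial vector $\Phi_0-H_0^{-1}P^\perp\mathcal V\Phi_0$ has squared norm $1+O(\kappa_r^2)$. Its energy is

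$$\inf\operatorname{spec}(\hat H+\bar V)-(1+O(\kappa_r))\langle\Phi_0,\mathcal B\Phi_0\rangle=-C_3r^{-3}+o(r^{-3}).$$

Finally, $C_3>0$ because $\beta>0$. ∎

## Appendix A. Existence of the limit (6.5)

Only finitely many steps of the bulk construction are involved. Let $\ell\to\infty$, and translate the time interval by multiples of $\tau_k$ so that it exhausts $\mathbb R$. Identify $\mathbb T$ with a cube centered at the origin, and realize all the fields as $\Pi$ applied to one white noise on $\mathbb R\times\mathbb R^3$. The projections $\Pi$ converge strongly, and their compressions to a bounded set converge in norm.

We claim that for each fixed polymer $X$ of level $j\le k$, the activity $K_j^{\rm b}(X)$ converges in probability. We also claim that for small $X$, the quantities $e_X$, $m_X$ and $Q_X$ converge in $\mathbb R$, in $L^2$ and in Hilbert–Schmidt norm.

The activity $K_0^{\rm b}(X)$ is an integral of phases against a finite path measure independent of $\ell$, so it converges. Suppose that $K_j^{\rm b}$ and the terms of $Q^{(j),\rm b}$ converge.

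Keep only the terms of $Q^{(j),\rm b}$ in a large bounded neighborhood of $X$. By Lemma 4.2, this changes the density and the covariance on $\mathcal F_{D_X}$ arbitrarily little, uniformly in $\ell$. The remaining finite sum defines a density relative to the white noise which converges in $L^8$. Lemmas 4.2 and 4.4 bound $K_j^{\rm b}(X)$ uniformly in $L^3(\gamma_0)$. So the product of the activity and the density converges in $L^2$, and its chaos kernels converge.

The quantities $e_X,m_X,Q_X$ are obtained from these kernels and from the covariance on the space of gradients on $D_X$. That space does not depend on $\ell$. The covariance on it is uniformly positive and converges in norm, and its difference from the free covariance converges in Hilbert–Schmidt norm. Hence $e_X,m_X,Q_X$ converge, and so does $J_X$.

The function $u^{\rm b}$ solves a periodic cell problem with convergent coefficients and exponential decay in time. So it converges locally, and each $\Theta_Y$ converges. Each $\mathbb E_XF_X$ is a ratio of conditional expectations of convergent, uniformly integrable functions, for a $\sigma$-algebra of the white noise that does not depend on $\ell$. Thus $K_{j+1}^{\rm b}(Y)$ converges, and the claim follows.

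This argument applies to every sequence, so the limits are independent of the sequence and are $\tau_k$-periodic in time. Hence, far from the ends of the time interval, $\mathsf B$ converges locally to a fixed $\tau_k$-periodic operator with exponential decay. The time average (6.5) therefore converges. ∎

## Appendix B. A lower bound on the dielectric function

Constants here may depend on $a$. By (3.1), Lemma 3.2(a) and the trial state $\Omega$,

$$\langle\mathcal K+V_{ee}+\|\mathcal E_\rho\|_2^2\rangle\le CN. \tag{B.1}$$

Since $v_s\ge c/|x|$ near the origin, the electron numbers $n_x$ of the cells also satisfy $\langle\sum n_x^2\rangle\le CN$.

Choose a smooth function $g$ on $\Lambda$ that equals $x_3$ outside the $2\varrho$-neighborhood of the nuclei and of $\partial\Lambda$. Let it be locally constant on the $\varrho$-neighborhood, with $|\nabla g|\le C$ uniformly in $\varrho$. Put $A=-\sum g(x_i)$. For small fixed $\varrho$, Hardy's inequality and (B.1) show that few electrons lie in the $2\varrho$-neighborhood. Hence

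$$\langle A\Psi,\hat H\mathsf D\Psi\rangle=\Big\langle\sum\partial_3g(x_i)\Big\rangle\ge\frac N2,\qquad\langle A\Psi,\hat HA\Psi\rangle\le CN.$$

Let $U_s$ be the unitary group that moves each electron along the flow of $\nabla g$. Then $\hat HA\Psi=\pm2\,\partial_sU_s\Psi|_{s=0}$. The flow is smooth and is the identity near the nuclei and the boundary.

Change variables in $\langle U_s\Psi,\hat HU_s\Psi\rangle$. For small $s$, the second derivative of the short-range energy is bounded by $C\langle\mathcal K+V_{ee}+\sum n_x^2\rangle$. The first two derivatives of $\mathcal E_\rho$ have squared norm at most $C\sum n_x^2$. Since the energy is minimal at $s=0$, we get $\langle U_s\Psi,\hat HU_s\Psi\rangle\le CNs^2$. By lower semicontinuity, $\langle A\Psi,\hat H^3A\Psi\rangle\le CN$.

The Cauchy–Schwarz inequality now gives

$$\frac{N^2}4\le\frac12\chi_{\mathsf D}(\xi)\,\langle A\Psi,\hat H(\hat H^2+\xi^2)A\Psi\rangle\le CN(1+\xi^2)\chi_{\mathsf D}(\xi).$$

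Thus $\beta(\xi)\ge c/(1+\xi^2)$. ∎

## References

[A] I. Anapolitanos, *Remainder estimates for the long range behavior of the van der Waals interaction energy*, Ann. Henri Poincaré 17 (2016).

[ABH] I. Anapolitanos, M. Badalyan, D. Hundertmark, *On the van der Waals interaction between a molecule and a half-infinite plate*, arXiv:2004.04771.

[AS] I. Anapolitanos, I. M. Sigal, *Long-range behavior of the van der Waals force*, Comm. Pure Appl. Math. 70 (2017).

[B] N. W. Bazley, *Lower bounds for eigenvalues with application to the helium atom*, Phys. Rev. 120 (1960).

[BY] D. Brydges, H.-T. Yau, *Grad φ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990).

[CDP] W.-K. Chen, N. Dafnis, G. Paouris, *Improved Hölder and reverse Hölder inequalities for Gaussian random vectors*, arXiv:1306.2410.

[CL] É. Cancès, M. Lewin, *The dielectric permittivity of crystals in the reduced Hartree–Fock approximation*, arXiv:0903.1944.

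[CM] F. Cornu, Ph. A. Martin, *Atom-wall dispersive forces: a microscopic approach*, arXiv:0909.1016.

[CS] É. Cancès, G. Stoltz, *A mathematical formulation of the random phase approximation for crystals*, arXiv:1109.2416.

[D] J. Dimock, *Infinite volume limit for the dipole gas*, arXiv:0812.1765.

[FP] J. Fröhlich, Y. M. Park, *Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems*, Comm. Math. Phys. 59 (1978).

[GK] K. Gawędzki, A. Kupiainen, *Block spin renormalization group for dipole gas and $(\nabla\phi)^4$*, Ann. Phys. 147 (1983).

[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[JKO] V. V. Jikov, S. M. Kozlov, O. A. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.

[Li] E. M. Lifshitz, *The theory of molecular attractive forces between solids*, Sov. Phys. JETP 2 (1956).

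[LJ] J. E. Lennard-Jones, *Processes of adsorption and diffusion on solid surfaces*, Trans. Faraday Soc. 28 (1932).

[LT] E. H. Lieb, W. E. Thirring, *Universal nature of van der Waals forces for Coulomb systems*, Phys. Rev. A 34 (1986).

[MS] J. D. Morgan, B. Simon, *Behavior of molecular potential energy curves for large nuclear separations*, Int. J. Quantum Chem. 17 (1980).

[O] M. Olivieri, *The Casimir–Polder effect for an approximate Pauli–Fierz model: the atom plus wall case*, arXiv:2208.02203.

[Sh] H. Shen, *A renormalization group method by harmonic extensions and the classical dipole gas*, arXiv:1311.2305.

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[Y] D. A. Yarotsky, *Ground states in relatively bounded quantum perturbations of classical lattice systems*, Comm. Math. Phys. 261 (2006).

[ZK] E. Zaremba, W. Kohn, *Van der Waals interaction between an atom and a solid surface*, Phys. Rev. B 13 (1976).
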